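\documentclass[11pt,oneside,reqno]{amsart}
\usepackage{geometry,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\A}{\mathbb A}
\newcommand{\Q}{\mathbb Q}
\newcommand{\D}{\mathbb D}
\newcommand{\V}{\mathbb V}
\newcommand{\K}{\mathbb K}
\newcommand{\kk}{\mathbf k}
\newcommand{\bu}{\mathbf u}
\newcommand{\bv}{\mathbf v}
\newcommand{\bx}{\mathbf x}
\newcommand{\by}{\mathbf y}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\cW}{\mathcal W}
\newcommand{\g}{\mathfrak g}
\newcommand{\oo}{\mathtt o}
\newcommand{\nh}{\mathrm{nh}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{Vol}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\diag}{diag}

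\title[The archimedean arithmetic Siegel--Weil formula]{The archimedean arithmetic Siegel--Weil formula on non-compact Shimura varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Garcia and Sankaran expressed the integrals of their Green currents through derivatives of Siegel Eisenstein series, for compact Shimura varieties of type $\mathrm O(p,2)$ and $\mathrm U(p,1)$. We determine these integrals for types $\mathrm O(p,2)$ and $\mathrm U(p,q)$, compact or not, in every genus and for Fourier coefficients of every rank. Their formula holds unchanged outside an explicit set of coefficients that come from the boundary. On that set the integral can diverge logarithmically, and we prove the asymptotic formula that replaces it.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Kudla's arithmetic Siegel--Weil formula \cite{K1} predicts that heights of special cycles are Fourier coefficients of the derivative of a Siegel Eisenstein series. Garcia and Sankaran \cite{GS} constructed Green currents for these cycles on Shimura varieties of type $\mathrm O(p,2)$ and $\mathrm U(p,q)$. They proved the archimedean part of the prediction under two hypotheses: the variety is compact, and $q=1$ in the unitary case.

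This paper removes both hypotheses. Compactness is the serious one, since it excludes every orthogonal Shimura variety over $\Q$ of dimension at least three. Without it, isotropic vectors contribute to the singular coefficients, and the largest genera lie outside Weil's range of convergence for theta integrals. We show that the formula nevertheless needs no correction, except in three families of cases. In those families we find the boundary terms.

\subsection{Main results}
Let $F$ be a totally real field. In the \emph{orthogonal case}, $\kk=F$ and $\V$ is a quadratic space over $\kk$ of signature $(p,2)$ at one real place. In the \emph{unitary case}, $\kk$ is a CM extension of $F$ with a fixed CM type, and $\V$ is a hermitian space of signature $(p,q)$ at one real place. We assume that $p,q\ge1$ and that $\V$ is positive definite at the other real places. Put $m=\dim\V$ and $\iota=[\kk:F]$. \emph{In the orthogonal case we put $q=1$.} The symmetric domain $\D$ then has dimension $pq$, and its tautological bundle $\cE$ has rank $q$.

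For a real place $\sigma$, let $X_\sigma$ be the complex Shimura variety of level $K$ for the group $\mathrm{GSpin}$ or $\mathrm U$ of the nearby space that is indefinite at $\sigma$. It is non-compact exactly when the Witt index $w$ of $\V$ is positive. In that case $F=\Q$ and we write $X$ for $X_\sigma$.

Fix a genus $r\geq1$ with $rq-1\le pq$, and set
\[
d=p+q-r,\qquad s_0=d/2,\qquad \kappa_0=\begin{cases}1,&d>0,\\2,&d=0.\end{cases}
\]
Let $\varphi_f\in\cS(\V(\A_f)^r)^K$, let $T$ be a symmetric (resp.\ hermitian) $r\times r$ matrix over $\kk$, and let $\by=(y_\sigma)$ be totally positive definite. To these data \cite{GS} attaches a current $\g(T,\by,\varphi_f)$ of type $(rq-1,rq-1)$ on each $X_\sigma$; its definition is recalled in \eqref{eq:green}.

On the analytic side, let
\[
\sum_T C_T(\by,s;\varphi_f)\,e^{2\pi i\tr(T\boldsymbol\tau)},\qquad \by=\operatorname{Im}\boldsymbol\tau,
\]
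be the Siegel Eisenstein series of parallel scalar weight $\iota m/2$ attached to $\varphi_f$, normalized as in \cite[\S5.2]{GS}. We will see that it is regular at $s_0$. Write $C_T(\by;\varphi_f)$ and $C'_T(\by;\varphi_f)$ for the value and the derivative of its coefficient there. Define $\kappa(T,\varphi_f)$ by the expansion
\begin{equation}\label{eq:kappa}
C_T'(t\cdot 1_r;\varphi_f)=(\text{constant})\cdot\log t+\kappa(T,\varphi_f)+o(1),\qquad t\to\infty,
\end{equation}
whose existence is part of our theorems. In the setting of \cite{GS}, this is the constant evaluated in terms of Whittaker functions in \cite[\S5.2]{GS}.

Let $c_j$ be the $j$th Chern form of $\cE^\vee$, and fix an invariant volume form $\mu$ on $\D$. Let $\eta$ be a polynomial in the $c_j$ of degree complementary to that of $\g(T,\by,\varphi_f)$. Define a number $\langle\eta\rangle$ by
\[
c_{q-1}\wedge c_q^{r-1}\wedge\eta=\langle\eta\rangle\,\mu .
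\]
It is non-zero when $\eta$ is a power of $c_1$, as one sees on the compact dual of $\D$.

On a non-compact variety, $\int\g\wedge\eta$ means $\lim_j\int\chi_j\,\g\wedge\eta$. Here the functions $\chi_j$ are compactly supported, uniformly bounded, uniformly Lipschitz, and tend to $1$ pointwise. We say that the integral \emph{converges} if the limit exists for every such sequence.

\begin{definition}
The matrix $T$ is a \emph{boundary index} if $q=1$, $1\le d\le w$, and $T$ is the moment matrix of an $r$-tuple in $\V_d=J^\perp/J$, where $J\subset\V$ is totally isotropic of dimension $d$.
\end{definition}

Boundary indices exist in exactly three situations:
\begin{enumerate}
\item $\V$ is isotropic and hermitian of signature $(p,1)$, and $r=p$;
\item $\V$ is isotropic and quadratic, and $r=p$;
\item $\V$ is quadratic of Witt index $2$, and $r=p-1$.
\end{enumerate}
In particular there are none when $q\ge2$, and none in the central case $s_0=0$.

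\begin{theorem}\label{thm:A}
Let $\V$ be any space as above, and let $T$ be a matrix of any rank that is not a boundary index. Then the integrals below converge, and
\[
-\frac{\iota\kappa_0}{2}\sum_\sigma\frac1{\vol(X_\sigma,\mu)}\int_{X_\sigma}\g(T,\by,\varphi_f)\wedge\eta
=\langle\eta\rangle\,\bigl(C_T'(\by;\varphi_f)-\kappa(T,\varphi_f)\bigr).
\]
\end{theorem}

When $q=1$ we put $\Omega=-c_1$ and take $\mu=\Omega^p$ and $\eta=\Omega^d$, so that $\langle\eta\rangle=(-1)^{r-1}$. If moreover $\V$ is anisotropic, Theorem \ref{thm:A} is the main theorem of \cite{GS}.

For boundary indices we need specific cutoffs. Fix a $K$-stable $\mathcal O_\kk$-lattice $L\subset\V$. A point $z\in X$ determines a lattice in the genus of $L$ together with a majorant. Let $\|z\|^{-1}$ be the length of its shortest non-zero vector. Fix a smooth function $\zeta$ equal to $1$ on $(0,1]$ and to $0$ on $[2,\infty)$, and put $\chi_R(z)=\zeta(\|z\|/R)$.

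\begin{theorem}\label{thm:B}
Suppose that $q=1$ and $1\le d\le w$, and let $T$ be a boundary index.
\begin{enumerate}
\item[(a)] The limit of $C_T(ty;\varphi_f)$ as $t\to\infty$ exists and is independent of $y$. Let $C_T^{\nh}(y;\varphi_f)$ be $C_T(y;\varphi_f)$ minus this limit.
\item[(b)] There is $\varphi_f'\in\cS(\V(\A_f)^r)$, independent of $T$ and $y$, such that as $R\to\infty$
\begin{multline*}
\frac{(-1)^r\iota}{2\vol(X,\Omega^p)}\int_X\chi_R\,\g(T,y,\varphi_f)\wedge\Omega^{d}
=C_T'(y;\varphi_f)-\kappa(T,\varphi_f)\\
+\iota d\,C_T^{\nh}(y;\varphi_f)\log R+C_T^{\nh}(y;\varphi_f')+o(1).
\end{multline*}
\item[(c)] If $\V_d$ is positive definite or zero, or if $T$ is positive semidefinite of rank $r-1$, then $C_T^{\nh}(y;\varphi_f)\ne0$ for suitable $\varphi_f$ and $y$.
\end{enumerate}
\end{theorem}

Part (c) covers every boundary index in situations (1) and (3), and a non-empty set of them in situation (2). Hence Theorem \ref{thm:A} holds for all $T$ and $\varphi_f$ \emph{if and only if} $(\V,r)$ is in none of the three situations. The function $\varphi_f'$ is constructed from the derivative of an intertwining operator; we do not evaluate it in closed form.

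As an example, take $\V=M_2(\Q)$ at level one, with $r=1$ and $T=0$. The value of the Eisenstein series is the non-holomorphic series of weight two, so $C_0^{\nh}(y)=-3/(\pi y)$. The mean value of $\chi_R\,\g(0,y)$ therefore grows like $(12/\pi y)\log R$.

The proof keeps the mechanism of \cite{GS}. The current is an integral over $t\ge1$ of a coefficient of the theta series of a Schwartz form $\nu$. The Siegel--Weil formula and a lowering operator convert the integral of this coefficient over $X$ into a $\by$-derivative of $C_T'$. We add three things.

First, an explicit formula for $\nu$ gives its weight for every $q$, and shows that its integrals along large isotropic subspaces vanish (Section \ref{sec:forms}). Second, this cancellation gives bounds near the cusps that are uniform in $t$ (Section \ref{sec:cusps}). Third, we prove a Siegel--Weil formula for truncated integrals (Section \ref{sec:SW}). We truncate by a theta series in $d$ auxiliary variables, which reduces the problem to the central point in genus $r+d$.

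Earlier results on non-compact varieties restrict the rank of $T$, the genus, or the dimension.
\begin{itemize}
\item For nonsingular $T$ and $s_0=0$, see Liu \cite{L} and Bruinier--Yang \cite{BY}.
\item On $\mathrm U(p,1)$, Chen \cite{C} uses star products to treat nonsingular $T$ that are not positive definite or have $r\ge p$, and also corank one at $s_0=0$.
\item For divisors, see Ehlen--Sankaran \cite{ES} on $\mathrm U(p,1)$ and Du--Yang \cite{DY} on modular curves.
\item All coefficients at $s_0=0$ are treated for modular curves in \cite{SSY,Z}, and for the product of two modular curves by Chen--Zhu \cite{CZ}.
\end{itemize}
The last of these is closest to the present paper. It also combines convergence of single Fourier coefficients with the regularized Siegel--Weil formula.

Several of our tools are borrowed. Lemma \ref{lem:wick} is a form of the Mathai--Quillen formula \cite{MQ}; for $\varphi$ it is the Fock model description of Kudla--Millson \cite{KM}, and a genus one form of the same shape as $\nu$ appears in \cite{FH}. The study of such forms at the boundary by Poisson summation follows Funke--Millson \cite{FM}. Regularization by a Hecke operator is taken from \cite{I}, and descent in the genus through constant terms from \cite{GT,GQT}.

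Our results concern the archimedean place only, whereas several of the works above also treat integral models. For Kudla's conjecture, Theorem \ref{thm:A} says that the terms depending on $\by$ match, with no contribution from the cusps. Theorem \ref{thm:B} identifies what a height pairing on a compactification must account for in the remaining cases.

\subsection{Notation and conventions}
Let $\K=\mathbb R$ (resp.\ $\mathbb C$) and $U_r=\mathrm O(r)$ (resp.\ $\mathrm U(r)$). The word hermitian means symmetric in the orthogonal case. The moment matrix $T(\bv)$ is half the Gram matrix of $\bv$, arranged so that $T(\bv\alpha)=\alpha^*T(\bv)\alpha$.

We write $y=\alpha\alpha^*$ with $\alpha\in\GL_r(\K)$ and $\det\alpha>0$. For a hermitian matrix $A$, the symbol $\partial_A$ denotes the derivative at $u=0$ along $u\mapsto\alpha e^{uA}\alpha^*$. At the point $ty$ we use $\sqrt t\alpha$ in place of $\alpha$. For positive semidefinite $T$ put
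\[
\ell_T(y)=\log\frac{\det'T\cdot\det y}{\det'(Ty)},
\]
where $\det'$ is the product of the non-zero eigenvalues. For other $T$ put $\ell_T=0$.

The letters $\gamma$ and $B$ denote small and large positive constants that may change from line to line. They and all implied constants are independent of the parameters $t\geq1$, $R\geq2$ and $a$. They are uniform for $\alpha$ and $A$ in compact sets.

\section{Schwartz forms on hermitian symmetric domains}\label{sec:forms}

\subsection{The forms $\varphi$ and $\nu$}
Let $V=V^+\oplus V^-$ be the completion of $\V$ at the indefinite place. Let $z_0\in\D$ correspond to $V^-$, with majorant $|v|^2=|v^+|^2+|v^-|^2$. Then
\begin{equation}\label{eq:maj}
|\bv|^2=2|\bv^-|^2+2\tr T(\bv),\qquad\bv\in V^r .
\end{equation}

We recall the following from \cite[\S2]{GS}. A vector $v$ gives a section $s_v$ of $\cE^\vee$, normalized so that $|s_v(z_0)|=|v^-|$, and a superconnection $\nabla_v=\nabla+i\sqrt{2\pi}(s_v+s_v^*)$ on $\wedge\cE$. Let $\mathsf N$ act on $\wedge^k\cE$ by $-k$, and put
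\[
\varphi^\oo(v)=(\tfrac i{2\pi})^q\tr_s(e^{\nabla_v^2})_{[2q]},\qquad
\nu^\oo(v)=(\tfrac i{2\pi})^{q-1}\tr_s(\mathsf Ne^{\nabla_v^2})_{[2q-2]}.
\]
For a tuple put
\[
\varphi^\oo(\bv)=\bigwedge_i\varphi^\oo(v_i),\qquad \nu_i^\oo(\bv)=\nu^\oo(v_i)\wedge\bigwedge_{i'\ne i}\varphi^\oo(v_{i'}),\qquad \nu^\oo=\sum_i\nu_i^\oo .
\]
Dropping the superscript means multiplying by $e^{-2\pi\tr T(\bv)}$. These forms are equivariant under the isometry group of $V$. In genus one, $\varphi(0)=c_q$ and $\nu(0)=c_{q-1}$. If $q=1$ and $D=\nabla s_v$, then at $z_0$
\begin{equation}\label{eq:rankone}
\varphi(v)=e^{-\pi|v|^2}(iD\wedge\overline D-\Omega),\qquad\nu(v)=e^{-\pi|v|^2}.
\end{equation}
If $T(\bx)>0$, the section $s_\bx$ is transverse to zero, and $\varphi^\oo(\sqrt t\,\bx)$ tends to the current $\delta_{\D_\bx}$ of its zero locus as $t\to\infty$.

Let $D_1(v),\dots,D_q(v)$ be the components of $\nabla s_v$ at $z_0$ in an orthonormal frame. They are $(1,0)$-forms depending linearly on $\overline{v^+}$. Put $D_{ij}=D_j(v_i)$ and $\omega_{ij}=\sqrt{-1}\,D_{ij}\wedge\overline{D_{ij}}$. Let $\cW=\exp(-\Delta/8\pi)$, where $\Delta$ is the Laplacian on polynomials in $\bv^+$.

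\begin{lemma}\label{lem:wick}
At $z_0$ we have
\[
\varphi(\bv)=e^{-\pi|\bv|^2}\,\cW\Bigl(\prod_{i,j}\omega_{ij}\Bigr),\qquad
\nu_i(\bv)=e^{-\pi|\bv|^2}\,\cW\Bigl(\sum_j\prod_{(i',j')\ne(i,j)}\omega_{i'j'}\Bigr).
\]
\end{lemma}
\begin{proof}
It suffices to treat $r=1$. In the orthogonal case there are coordinates in which $D=\sqrt2\sum v_k\,dz_k$ and $\Omega=\frac i{2\pi}\sum dz_k\wedge d\bar z_k$ at $z_0$. The claim is then \eqref{eq:rankone}.

In the unitary case use the chart $Z\in M_{p\times q}(\mathbb C)$, and frame $\cE$ by the columns of $\binom Z1$. The metric is $1-Z^*Z$. Hence at $z_0$ the curvature is $-dZ^*\wedge dZ$, and $D_j(v)=\sum_k\bar v_k\,dZ_{kj}$. Let $\epsilon_j$ be exterior multiplication by the $j$th frame vector, and put
\[
\tau_k=i\sqrt{2\pi}\sum_jdZ_{kj}\,\epsilon_j^*,\qquad\tau_k'=i\sqrt{2\pi}\sum_jd\bar Z_{kj}\,\epsilon_j .
\]
Then
\[
\nabla_v^2+2\pi|v^-|^2=\sum_k(\bar v_k\tau_k+v_k\tau_k')+\sum_{k,j,j'}dZ_{kj'}\wedge d\bar Z_{kj}\,\epsilon_j\epsilon_{j'}^*.
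\]
In each term the form degree equals the length of the word in the $\epsilon_j,\epsilon_j^*$. Also $\mathsf N=-\sum\epsilon_j\epsilon_j^*$ has length two. So only words of length $2q$ enter $\varphi$ and $\nu$. The supertrace kills shorter words, so we may compute as if all the $\epsilon_j,\epsilon_j^*$ anticommuted.

The curvature term then becomes $-\frac1{2\pi}\sum\tau_k\tau_k'$, the $\tau_k,\tau_k'$ commute, and
\[
\exp\sum_k\bigl(\bar v_k\tau_k+v_k\tau'_k-\tfrac1{2\pi}\tau_k\tau_k'\bigr)=\cW\exp\sum_k(\bar v_k\tau_k+v_k\tau_k').
\]
The last exponential is a product over $j$ of rank one factors without curvature. By \eqref{eq:rankone}, the $j$th factor contributes $\omega_{1j}$, or contributes $1$ if it carries the $j$th summand of $\mathsf N$.
\end{proof}

\subsection{Behaviour under the Weil representation}
Let $G_r$ be $\mathrm{Mp}_{2r}$ or $\mathrm U(r,r)$, and let $K_r'\subset G_r(\mathbb R)$ be the standard maximal compact subgroup. Let $I_r(s)$ be the degenerate principal series attached to $\V$. A Schwartz function $\phi$ gives a section $\lambda(\phi)(g)=\omega(g)\phi(0)$ in $I_r(s_0)$, which we extend to a standard section.

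At a real place, $K'_r$-types occur in $I_r(s)$ with multiplicity one. Let $l$ be the scalar weight of $\varphi$. Let $\lambda_0$ be $l+(0,\dots,0,-2)$ in the orthogonal case, and $l+((0,\dots,0,-1),(0,\dots,0,1))$ in the unitary case. With the positive roots of \cite[\S\S3.1--3.2]{GS}, let $\Phi^l$ and $\Phi^{\lambda_0}$ be the highest weight vectors of these weights that equal $1$ at the identity. It is shown there that the lowering operator $X_r^-$ of the last copy of $\mathrm{SL}_2$ satisfies
\begin{equation}\label{eq:X}
X_r^-\Phi^l(s)=\tfrac\iota2(s-s_0)\,\Phi^{\lambda_0}(s).
\end{equation}

\begin{proposition}\label{prop:nu}
\begin{enumerate}
\item[(a)] There are forms $\nu_A$, linear in the hermitian matrix $A$, such that $\nu_{E_{ii}}=\nu_i$ and $\nu_A(\bv g)=\nu_{gAg^*}(\bv)$ for $g\in U_r$. At $z_0$, the form $\nu_A^\oo$ is $e^{-2\pi|\bv^-|^2}$ times a polynomial of total degree at most $2rq-2$, and of degree at most $2q$ in each $v_i$. If $\bx\in V^n$, and $A',A''$ are the diagonal blocks of $A$ of sizes $r-n$ and $n$, then
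\begin{equation}\label{eq:split}
\nu_A(0,\bx)=\tr(A')\,c_{q-1}c_q^{r-n-1}\varphi(\bx)+c_q^{r-n}\nu_{A''}(\bx).
\end{equation}
\item[(b)] We have $\lambda(\varphi)=c_q^r\,\Phi^l$ and $\lambda(\nu_r)=c_{q-1}c_q^{r-1}\,\Phi^{\lambda_0}$.
\item[(c)] Let $J\subset V$ be totally isotropic of dimension $k$. The integral of $\nu_A$ over any coset of $J^r$ in $(J^\perp)^r$ vanishes if $k>p+1-r$. The same holds for $\varphi$ if $k>p-r$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $\mathbf D$ be the wedge product of all the $D_{ij}$ in a fixed order. Let $\mathbf D_{ij}$ be the product with $D_{ij}$ omitted, signed as a cofactor. If each row $(D_{ij})_i$ is multiplied on the right by $g\in\GL_r(\mathbb C)$, then $\mathbf D$ is multiplied by $(\det g)^q$, and each column $(\mathbf D_{ij})_i$ by $(\det g)^qg^{-1}$.

By Lemma \ref{lem:wick}, a suitable constant multiple of
\[
e^{-\pi|\bv|^2}\,\cW\Bigl(\sum_{i,i',j}A_{ii'}\,\mathbf D_{ij}\wedge\overline{\mathbf D_{i'j}}\Bigr)
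\]
equals $\nu_i$ for $A=E_{ii}$. We take it as $\nu_A$. Equivariance and the degree bounds follow at once. For \eqref{eq:split}, average $A$ over $U_{r-n}$, which fixes $(0,\bx)$, and then diagonalize $A''$. This reduces the identity to the definition of the $\nu_i$.

The map $P\mapsto e^{-\pi|\bv|^2}\cW(P)$ passes from the Fock model to the Schr\"odinger model. In the Fock model, $K_r'$ acts on polynomials in $\bv^+$ by linear substitutions, twisted by a character. In the unitary case its two factors act separately on $\bv^+$ and $\overline{\bv^+}$. The polynomial $\mathbf D\wedge\overline{\mathbf D}$ has weight $l$. So the $\nu_A$ span the twist by $l$ of $\mathrm{Sym}^2(\mathrm{std}^\vee)$, resp.\ of $\mathrm{std}^\vee\boxtimes\mathrm{std}$, and $\nu_r$ is a highest weight vector of weight $\lambda_0$. Multiplicity one and evaluation at the identity give (b).

For (c), choose orthonormal bases of $V^\pm$ such that $J$ is spanned by the $e_j^++e_j^-$ with $j\le k$. A coset is parametrized by the first $k$ rows $\xi$ of $\bv^+$. On it, $e^{-\pi|\bv|^2}$ is a constant times $e^{-2\pi|\xi|^2}$. Convolution with this Gaussian is a positive multiple of $\exp(\Delta_\xi/8\pi)$. Integration therefore replaces $\cW(P)$ by a positive multiple of $\cW(P|_{\xi=0})$.

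When $\xi=0$, any $p-k+1$ of the forms $D_{ij}$ with the same index $j$ are linearly dependent. Each $\mathbf D_{ij}$ contains $r-1$ such factors, and $\mathbf D$ contains $r$. This proves (c).
\end{proof}

\section{Theta coefficients near the cusps}\label{sec:cusps}

\subsection{Reduction theory}
Fix $\sigma$ and replace $\V$ by the corresponding nearby space. Write $X$, $y$, $T$ for $X_\sigma$, $y_\sigma$, $\sigma(T)$. Let $H=\mathrm{SO}(\V)$ or $\mathrm U(\V)$, and give $[H]=H(F)\backslash H(\A)$ volume one. All our forms are pulled back along the finite map from $X$ to a quotient of $[H]$. After averaging test functions over the fibres of this map, mean values over $X$ become integrals over $[H]$.

Let $\Gamma$ be the full group of rational isometries of $\V$, and put $H_\A=\Gamma H(\A)$. Then $[H]=\Gamma\backslash H_\A$, and $\Gamma$ is transitive on totally isotropic subspaces of each dimension.

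Choose hyperbolic pairs $e_i,e_i^*$ in $\V$ for $1\le i\le w$. Put $W_k=\langle e_1,\dots,e_k\rangle$ and $\V_k=W_k^\perp/W_k$. Let $\mathcal A$ be the set of $a=(a_1\ge\dots\ge a_w\ge1)$, acting at infinity by $e_i\mapsto a_ie_i$ and $e_i^*\mapsto a_i^{-1}e_i^*$. We put $a_k=1$ for $k>w$. Set
\[
N=p+q=r+d,\qquad\delta(a)=\prod_ia_i^{\iota(N+1-2i)}.
\]
By reduction theory, every sufficiently large compact set $C\subset H_\A$ satisfies $H_\A=\Gamma\mathcal AC$ and
\begin{equation}\label{eq:siegel}
\int_{[H]}|\Theta|\ll\int_{\mathcal A}M(\Theta,a)\,d^\times a,\qquad\text{where } M(\Theta,a)=\delta(a)^{-1}\int_C|\Theta(ac)|\,dc,
\end{equation}
for measurable $\Theta$. If $w=0$, then $\mathcal A$ is a point and we put $\|h\|=1$. If $w>0$, let $\Lambda(h)=h_\infty^{-1}(\V\cap h_f\widehat L)$. Then $\|h\|=1/\min\Lambda(h)$ and $\|ac\|\asymp a_1$. As $\log\|h\|$ is Lipschitz, the $\chi_R$ are uniformly Lipschitz. We will use the identity
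\begin{equation}\label{eq:Delta}
\Delta_j(a):=(a_1\cdots a_w)^{\iota j}\delta(a)^{-1}=\prod_{k=1}^w(a_k/a_{k+1})^{\iota k(k+j-N)}.
\end{equation}

Let $f$ be one of the Schwartz functions $\nu_A\wedge\eta/\mu$ or, if $r\le p$, $\varphi\wedge c_q^{p-r}/\mu$, evaluated at $z_0$. Its \emph{depth} is $p+1-r$ in the first case and $p-r$ in the second. Put
\[
\Theta_T(\alpha,h)=\sum_{\bv\in\V^r,\ T(\bv)=T}\varphi_f(h_f^{-1}\bv)\,f^\oo(h_\sigma^{-1}\bv\alpha).
\]
For $1\le k\le w$, define $\Theta_T^k$ by restricting the sum to $(W_k^\perp)^r$ and replacing the sum over each coset of $W_k^r$ by the integral over the adelic coset.

Let $k_*$ be the largest $k\le\min(w,\text{depth})$ such that $\V_k$ represents $T$. If $\V$ does not represent $T$, then $\Theta_T=0$ and we put $k_*=0$. By Proposition \ref{prop:nu}(c), $\Theta_T^k=0$ for $k>k_*$.

We always have $k_*\le d$. The equality $k_*=d>0$ holds exactly when $f$ comes from $\nu_A$ and $T$ is a boundary index. We call this the \emph{boundary case} and all others the \emph{interior case}. Put $\Upsilon(a)=a_d/a_1$ in the boundary case and $\Upsilon(a)=1/a_1$ in the interior case. For $j=r$ the exponents in \eqref{eq:Delta} are $\iota k(k-d)$, so for some fixed $B_0>0$
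\begin{equation}\label{eq:Ups}
\Delta_r(a)\ll\Upsilon(a)\,a_{k_*+1}^{B_0}.
\end{equation}

\begin{lemma}\label{lem:poisson}
For $c\in C$ and $1\le k\le w$,
\begin{equation}\label{eq:P1}
|\Theta_T-\Theta_T^k|(\sqrt t\alpha,ac)\ll t^{rq}(a_1\cdots a_w)^{\iota r}e^{-\gamma a_k^2/t}.
\end{equation}
Moreover, for any $w\geq0$,
\begin{equation}\label{eq:P2}
\delta(a)^{-1}|\Theta_T(\sqrt t\alpha,ac)|\ll t^{rq}\,\Upsilon(a)\,a_{k_*+1}^{B_0}\,e^{-\gamma a_{k_*+1}^2/t}\ll t^B\,\Upsilon(a)\,a_{k_*+1}^{-1}.
\end{equation}
If $T$ is not positive semidefinite, these bounds hold with an extra factor $e^{-\gamma t}$.
\end{lemma}
\begin{proof}
The tuples that occur lie in a fixed lattice. By \eqref{eq:maj}, the term of $\bv$ is $\ll t^{rq}e^{-\gamma|a^{-1}\bv|^2}$. Summing gives $|\Theta_T|\ll t^{rq}(a_1\cdots a_w)^{\iota r}$. Tuples outside $(W_k^\perp)^r$ have $|a^{-1}\bv|\gg a_k$, so their contribution satisfies \eqref{eq:P1}.

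Group the other tuples into cosets of a lattice $\Xi\subset W_k^r$ under which all the functions $\varphi_f(c_f^{-1}\cdot)$ are invariant. Transport a coset by $\bv\mapsto(ac_\infty)^{-1}\bv\alpha$, and let $\bv_0$ be the point of its real affine span nearest to the origin. The moment matrix is constant on this span. So \eqref{eq:maj} gives
\[
f^\oo(\sqrt t(\bv_0+\xi))=P(\sqrt t\,\xi)\,e^{-\pi t|\xi|^2},
\]
where $P$ has bounded degree and coefficients $\ll t^{rq}e^{-\gamma|\bv_0|^2}$.

The transported lattice has covolume $\asymp(a_1\cdots a_k)^{-\iota r}$, and its dual has minimum $\gg a_k\geq1$. Apply Poisson summation. The zero frequencies add up to $\Theta_T^k$. For each coset the other frequencies contribute
\[
\ll t^{rq}e^{-\gamma|\bv_0|^2}(a_1\cdots a_k)^{\iota r}e^{-\gamma a_k^2/t}.
\]
The sum of $e^{-\gamma|\bv_0|^2}$ over the cosets is $\ll(a_{k+1}\cdots a_w)^{\iota r}$. This proves \eqref{eq:P1}.

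For \eqref{eq:P2}, combine \eqref{eq:Ups} with \eqref{eq:P1} for $k=k_*+1$, or with the first bound of the proof if $k_*=w$. Finally, if $T$ has a negative eigenvalue, then $|(\bv\alpha)^-|$ is bounded below on the set $T(\bv)=T$. This gives the extra factor in every step.
\end{proof}

In the interior case it follows that $\Theta_T(\alpha,\cdot)$ is integrable, and that
\begin{equation}\label{eq:tail}
\int_{\|h\|>R}|\Theta_T(\alpha,h)|\,dh\ll R^{-1/2}.
\end{equation}

\subsection{Behaviour for large $t$}
Let $f=\nu_A\wedge\eta/\mu$ and $n=\operatorname{rk}T$. For a function $\chi$ on $X$ put
\[
I_\chi(\alpha,A)=\int_{[H]}\chi(h)\,\Theta_T(\alpha,h)\,dh,\qquad
z(\chi)=\frac1{\vol(X,\mu)}\int_{Z(T,\varphi_f)}\chi\,\eta' .
\]
Here $Z(T,\varphi_f)$ is the weighted special cycle and $\eta'=c_{q-1}c_q^{r-n-1}\eta$. We put $\eta'=0$ if $n=r$.

\begin{proposition}\label{prop:larget}
The integral $z(1)$ converges absolutely, and $z(\chi_R)=z(1)+O(R^{-1/2})$. Let $\chi$ have bounded supremum and Lipschitz constant. In the interior case,
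\[
I_\chi(\sqrt t\alpha,A)=z(\chi)\,\partial_A\ell_T(y)+O(t^{-1/8})
\]
uniformly in $\chi$. In the boundary case the same holds for $\chi=\chi_R$, with error $O(t^{-1/8}\log^2R)$.
\end{proposition}
\begin{proof}
If $T$ is not positive semidefinite, the cycle is empty and Lemma \ref{lem:poisson} suffices. Otherwise, a rational change of basis alters $\ell_T$ only by a constant. So we may assume that $T=\diag(0,S)$, where $S>0$ has size $n$ and is represented by $\V$. By $U_r$-equivariance we may take $\alpha=\left(\begin{smallmatrix}\alpha'&\alpha_0\\0&\alpha''\end{smallmatrix}\right)$. Then $\partial_A\ell_T=\tr A'$.

The tuples in $\Theta_T$ are $(\bu,\bx)$ with $T(\bx)=S$, $T(\bu)=0$ and $\bu\perp\bx$. Write
\[
\Theta_T(\sqrt t\alpha,\cdot)=\Theta_{\rm I}+\Theta_{\rm II}+\Theta_{\rm III}.
\]
The first two terms are the contributions of $\bu=0$ given by the two summands in \eqref{eq:split}. The third is the contribution of $\bu\ne0$.

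\emph{Two local estimates.} Suppose that $T(\bx)$ stays in a compact set of positive definite matrices. Let $\beta$ be a Lipschitz form supported in a fixed compact subset of $\D$. Then
\begin{gather}
\int_Ct^{nq}(1+|c^{-1}\bx|)^Be^{-2\pi t|(c^{-1}\bx)^-|^2}dc\ll e^{-\gamma|\bx|^2},\label{eq:loc1}\\
\int_\D(\varphi^\oo(\sqrt t\bx)-\delta_{\D_\bx})\wedge\beta\ll t^{-1/2}e^{-\gamma|\bx|^2}\|\beta\|_{\rm Lip}.\label{eq:loc2}
\end{gather}
For large $\bx$ both follow from \eqref{eq:maj}. For bounded $\bx$, use the $nq$ complex components of $s_\bx$ as coordinates transverse to $\D_\bx$. A Gaussian integral then gives \eqref{eq:loc1}. Next, $\varphi^\oo(\sqrt t\bx)=e^{-2\pi t|s_\bx|^2}\sum_{j\le nq}t^j\beta_j$ with smooth forms $\beta_j$. So its pairing with $\beta$ has a limit, approached at the rate $t^{-1/2}\|\beta\|_{\rm Lip}$. The limit is $\delta_{\D_\bx}$, as recalled in Section \ref{sec:forms}.

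\emph{Counting the tuples $\bx$.} Let $k_0\le w$ be maximal such that $\V_{k_0}$ represents $S$. If $k_0<w$, no $\bx$ is orthogonal to $W_{k_0+1}$. Since $S>0$ we have $k_0+n\le p<N$, so the exponents in $\Delta_n$ with $k\le k_0$ are negative. Therefore
\begin{equation}\label{eq:count}
\delta(a)^{-1}\sum_\bx e^{-\gamma|a^{-1}\bx|^2}\ll\Delta_n(a)\,e^{-\gamma a_{k_0+1}^2}\ll a_1^{-1}.
\end{equation}
By \eqref{eq:loc1} and the degree bounds, $M(\Theta_{\rm I},a)\ll a_1^{-1}$ and $M(\Theta_{\rm II},a)\ll t^{-1}a_1^{-1}$.

Fix a smooth bump function $\varpi\geq0$ on $\D$ of mass one. The mean value over $X$ of a measure $U$ equals $\int_{[H]}(h^*U)(\varpi)\,dh$. Apply this to the cycle, using \eqref{eq:siegel} and \eqref{eq:count}; this gives the assertions about $z$. Apply it to the difference between $\Theta_{\rm I}$ and its limit, using also \eqref{eq:loc2}; this gives
\[
\int\chi\,\Theta_{\rm I}=\tr(A')\,z(\chi)+O(t^{-1/2}).
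\]

\emph{The isotropic terms.} Write $a=a'b$, where $a'_i=\min(a_i,\sqrt t)$ and $b_i=\max(1,a_i/\sqrt t)$. Both factors lie in $\mathcal A$. We have $(\bu,\bx)\alpha=(\bu\alpha',\bu\alpha_0+\bx\alpha'')$. The first entry has moment matrix $0$ and the second has moment matrix $\alpha''^*S\alpha''$. By \eqref{eq:maj} and \eqref{eq:loc1}, the absolute value of the term of $(\bu,\bx)$ has integral over $C$
\[
\ll e^{-\gamma t|a^{-1}\bu|^2-\gamma|a^{-1}\bx|^2}.
\]
The sum of the first factor over $\bu\ne0$ is $\ll(b_1\cdots b_w)^{\iota(r-n)}e^{-\gamma t/a_1^2}$. Apply the last inequality of \eqref{eq:count} to $a'$, and \eqref{eq:Ups} to $b$. Since $e^{-\gamma t/a_1^2}/a_1'\ll t^{-1/2}$, we get
\begin{equation}\label{eq:III}
M(\Theta_{\rm III},a)\ll\Delta_n(a')\,e^{-\gamma a_{k_0+1}^2}\,\Delta_r(b)\,e^{-\gamma t/a_1^2}\ll t^{-1/2}\,\Upsilon(b)\,b_{k_*+1}^{B_0}.
\end{equation}
Here $t^{-1/2}\Upsilon(b)$ is at most $t^{-1/4}a_1^{-1/2}$ in the interior case, and at most $t^{-1/2}$ in the boundary case.

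We use \eqref{eq:III} when $b_{k_*+1}^{B_0}\le t^{1/8}$. In the opposite range, the first bound in \eqref{eq:P2} gives $M(\Theta_T,a)\ll t^{-1}\Upsilon(a)$. There we also have $a_1>\sqrt t$, so $M(\Theta_{\rm I}+\Theta_{\rm II},a)\ll t^{-1/4}a_1^{-1/2}$. Thus for all $a$
\[
M(\Theta_{\rm II}+\Theta_{\rm III},a)\ll\begin{cases}t^{-1/8}a_1^{-1/2}&\text{in the interior case,}\\t^{-1/8}&\text{in the boundary case.}\end{cases}
\]
Now integrate using \eqref{eq:siegel}. In the boundary case $w\le2$, and only $a_1\ll R$ contributes.
\end{proof}

\subsection{Logarithmic growth}
In this subsection we are in the boundary case. Thus $F=\Q$, and either $d=1$ or $d=w=2$. Put $J=W_d$, let $\Gamma_J\subset\Gamma$ be its stabilizer, and put $\Lambda_J(h)=h_\infty^{-1}(J\cap h_f\widehat L)$.

Let $\cL$ be the space of positive definite $\mathcal O_\kk$-lattices of rank $d$ up to isometry. It is a quotient of $\GL_d(\kk)\backslash\GL_d(\A_\kk)$. We normalize the Haar measure so that its image under $\Lambda\mapsto\min\Lambda$ is $dx/x$.

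Fix $0<\varepsilon\le1/100$. Let $Y_R\subset\Gamma_J\backslash H_\A$ be the set of $h$ such that $R^{1-\varepsilon}\le\|h\|\le R^{1+2\varepsilon}$ and the vectors of $\Lambda(h)$ of length at most $R^{-1/2}$ span $h_\infty^{-1}J$. It injects into $[H]$.

\begin{lemma}\label{lem:cusp}
Let $\psi$ be a measurable function on $\cL$ that is $O(\min(x,x^{-1})^j)$ for every $j$, where $x=\min\Lambda$. Let $\psi_R$ be measurable functions on $[H]$ such that
\begin{enumerate}
\item[(i)] $\psi_R=O(R^{1/10})$ everywhere, and $\psi_R=0$ for $\|h\|>R^{1+2\varepsilon}$;
\item[(ii)] $\psi_R=O(R^{-1})$ for $\|h\|<R^{1-\varepsilon}$;
\item[(iii)] $\psi_R(h)=\psi(R\Lambda_J(h))+O(R^{-1})$ on $Y_R$.
\end{enumerate}
Then there is a function $b_T$, independent of $\psi$ and $\psi_R$, such that
\[
\int_{[H]}\psi_R\,\Theta_T(\sqrt t\alpha,\cdot)=b_T(\sqrt t\alpha)\int_\cL\psi+O(t^BR^{-1/4}).
\]
\end{lemma}
\begin{proof}
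By \eqref{eq:P2}, the integral of $|\Theta_T|$ over $\|h\|\le R^2$ is $\ll t^B\log R$. So the errors in (ii) and (iii) are negligible.

Let $R^{1-\varepsilon}\le\|ac\|\le R^{1+2\varepsilon}$. The part of $\Lambda(ac)$ in $W_k$ is spanned by vectors of length $\ll1/a_k$, and the vectors outside it have length $\gg1/a_{k+1}$. Since $d\in\{1,w\}$, for large $R$ the point $ac$ lies in the image of $Y_R$ only if $ac\in Y_R$. In that case $a_d\gg R^{1/2}$. Otherwise $a_d\ll R^{1/2}$ or $a_{d+1}\gg R^{1/2}$.

By \eqref{eq:P2} and (i), the points of the second kind contribute $\ll t^BR^{1/10-1/2+\varepsilon}\log R$. On $Y_R$, the bound \eqref{eq:P1} lets us replace $\Theta_T$ by $\Theta_T^d$ with total error $O(t^BR^{-1})$. It remains to evaluate $\int_{Y_R}\psi(R\Lambda_J)\,\Theta_T^d$.

We first integrate over all of $\Gamma_J\backslash H_\A$. Use the Iwasawa decomposition $h=ugh_0c$. Here $u$ is in the unipotent radical of the stabilizer of $J$, $g\in\GL(J)(\A)$, $h_0$ is an isometry of $\V_d(\A)$, and $c$ lies in a compact set. We have $\Theta_T^d(h)=|\det g|_{\A_\kk}^r\Theta_T^d(h_0c)$. The modulus character is $|\det g|_{\A_\kk}^{N-d}$, and $N-d=r$. So the integral factors as $b_T\int_\cL\psi$, where
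\begin{equation}\label{eq:bT}
b_T=\iint\Theta_T^d(h_0c)\,dh_0\,dc
\end{equation}
for suitable positive measures.

The domain of $h_0$ is compact unless $d=1$ and $w=2$. In that case $\delta(a)^{-1}\Theta_T^1(ac)$ is independent of $a_1$. Letting $a_1\to\infty$ in \eqref{eq:P1} and \eqref{eq:P2} bounds it by $t^Ba_2^{-1}$. So \eqref{eq:bT} converges absolutely, and the part with $\|h_0\|\gg R^{1/2}$ is $O(t^BR^{-1/2})$.

Finally, consider the complement of $Y_R$. By the decay of $\psi$ we may assume that $R^{-1-2\varepsilon}\le\min\Lambda_J\le R^{-1+\varepsilon}$. There are two possibilities.

In the first, $d=2$ and the second minimum of $\Lambda_J$ exceeds $R^{-1/2}$. The ratio of the two minima is then at least $R^{1/2-\varepsilon}$. The integral of $|\psi|$ over such lattices is $O(R^{-1/2+\varepsilon})$.

In the second, $J$ is spanned by vectors of length at most $R^{-1/2}$, and some vector outside $J$ is also that short. The form takes values in a fixed fractional ideal on $\Lambda(h)$, so this vector is orthogonal to $J$ for large $R$. Its image in $\V_d$ shows that $\|h_0\|\gg R^{1/2}$.

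Both possibilities contribute $O(t^BR^{-1/4})$.
\end{proof}

Apply the lemma to $\psi_R=R\,\partial_R\chi_R$, with $\psi=-x^{-1}\zeta'(1/x)$ and $\int_\cL\psi=1$. Integrating in $R$ shows that, for some function $j_T$,
\begin{equation}\label{eq:log}
\int_{[H]}\chi_R\,\Theta_T(\sqrt t\alpha,\cdot)=j_T(\sqrt t\alpha)+b_T(\sqrt t\alpha)\log R+O(t^BR^{-1/4}).
\end{equation}

\section{Siegel Eisenstein series and a truncated Siegel--Weil formula}\label{sec:SW}

\subsection{Known results}
Let $E(g,s,\Phi)$ be the Siegel Eisenstein series of a standard section, and let $\mathcal M(s)$ be the global intertwining operator. We use the following facts; see \cite{KR} and \cite[\S\S5--7]{GQT}.
\begin{enumerate}
\item[(S1)] In genus $r$, the series has at most a simple pole at $s_0>0$. In genus $N$, both $E$ and $\mathcal M$ are holomorphic at $0$. We have $E(g,s,\Phi)=E(g,-s,\mathcal M(s)\Phi)$ and $\mathcal M(-s)\mathcal M(s)=1$.
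\item[(S2)] At a finite place, $I_N(0)$ is the direct sum of the spaces $\mathcal R(U)=\lambda(\cS(U^N))$. Here $U$ runs over the local spaces of dimension $m$, with the discriminant of $\V$ in the orthogonal case. The operator $\mathcal M(0)$ acts on $\bigotimes_v\mathcal R(U_v)$ by $1$ if the $U_v$ come from a global space, and by $-1$ otherwise \cite[Lemma 6.3]{GQT}.
\item[(S3)] Suppose that $\V$ is anisotropic, or that the genus is $N$ and the theta series $\Theta(g,\cdot\,;\phi)$ is rapidly decreasing. Then $E(g,s,\lambda(\phi))$ is regular at the Siegel--Weil point, with value $\kappa_0\int_{[H]}\Theta(g,h;\phi)\,dh$. In genus $N$ this point is $0$ and $\kappa_0=2$.
\end{enumerate}
The first case of (S3) is \cite[Theorem 7.1]{GQT}. The second is the regularized formula at $s=0$ (see also \cite[Theorem 3.1]{W}), since regularization does not change a rapidly convergent integral.

In the orthogonal case these sources integrate over $\mathrm O(\V)$. This makes no difference for our Schwartz functions. They are fixed by a reflection at the real places and at the auxiliary prime used below. At any other prime, an $\mathrm{SO}$-invariant functional in genus less than $m$ is $\mathrm O$-invariant \cite[Appendix]{R}; compare \cite[\S4]{K2}.

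\subsection{Truncated theta integrals}
For a standard section $\Phi$ of $I_r(s)$, define Laurent coefficients depending on $T$ and $\alpha$ by
\begin{equation}\label{eq:laurent}
(\det y)^{-\iota m/4}e^{2\pi\tr(Ty)}E_T(m(\alpha),s,\Phi)=\frac{\mathsf A_{-1}(\Phi)}{s-s_0}+\mathsf A_0(\Phi)+\cdots .
\end{equation}
If $F\neq\Q$, the normalizing factor is a product over the real places, and we complete $f$ by Gaussians at the definite places.

\begin{proposition}\label{prop:SW}
Let $\Phi=\lambda(f\otimes\varphi_f)$.
\begin{enumerate}
\item[(a)] If $f=\varphi\wedge c_q^{p-r}/\mu$, then $\mathsf A_{-1}(\Phi)=0$ for every $T$.
\item[(b)] If $f=\nu_r\wedge\eta/\mu$ and $T$ is not a boundary index, then $\kappa_0\int_{[H]}\Theta_T=\mathsf A_0(\Phi)$.
\item[(c)] Let $q=1$ and $f=\nu_r\wedge\Omega^d/\Omega^p$. There is $\varphi'_f$ such that, for every $\alpha$ and every boundary index $T$,
\[
b_T=\iota d\,\mathsf A_{-1}(\Phi),\qquad j_T=\mathsf A_0(\Phi)+\mathsf A_{-1}(\lambda(f\otimes\varphi_f')).
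\]
\end{enumerate}
\end{proposition}
\begin{proof}
By (S3) we may assume that $\V$ is isotropic. By linearity we may assume that $\varphi_f$ is factorizable.

\emph{Step 1: a theta series as cutoff.} Take the Fourier transform of $|\det u|^2e^{-\pi|u|^2}$ on $M_d(\K)$, scaled to have value $1$ at the origin. By $U_d$-invariance it has the form $P(u^*u)e^{-\pi|u|^2}$ for a polynomial $P$. The same formula defines a function $\vartheta$ on $d$-tuples in any positive definite space, with the Gram matrix in place of $u^*u$. In particular it defines one on $V^d$, using the majorant. Put
\[
\theta_R(h)=\sum_{\bu\in\Lambda(h)^d}\vartheta(R\bu),\qquad\qquad\vartheta(\Lambda)=\sum_{\bu\in\Lambda^d}\vartheta(\bu)\quad\text{for $\Lambda$ of rank $d$}.
\]
If $d=0$, then $\theta_R=1$. We have $\theta_R\ll(1+\|h\|/R)^B$, and $\theta_R=1+O(e^{-\gamma R^2/\|h\|^2})$ for $\|h\|\le R$. Choose $\varepsilon$ so small that $\theta_R\ll R^{1/10}$ for $\|h\|\le R^{1+2\varepsilon}$.

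Likewise $\vartheta(\Lambda)-1$ decays rapidly as $\min\Lambda\to\infty$. In the Poisson dual of the sum $\vartheta(\Lambda)$, only linearly independent tuples occur. Each contains a vector of length $\gg1/\min\Lambda$. Hence $\vartheta(\Lambda)$ decays rapidly as $\min\Lambda\to0$.

Put $\widetilde\phi=(\vartheta\otimes1_{\widehat L^d})\otimes(f\otimes\varphi_f)$, a Schwartz function in genus $N$, and put $\widetilde\Phi=\lambda(\widetilde\phi)$. Let $Q\subset G_N$ be the standard parabolic with Levi factor $\GL_d\times G_r$. For $g\in G_r(\A)$, let $g_R=(R\cdot1_d,g)$, with $R$ placed at infinity. Then
\[
\Theta(g_R,h;\widetilde\phi)=R^{\iota dm/2}\,\theta_R(h)\,\Theta(g,h;f\otimes\varphi_f).
\]
Let $\mathsf E(R)$ be the $T$th Fourier coefficient of $g\mapsto\frac12R^{-\iota dm/2}E(g_R,0,\widetilde\Phi)$, normalized as in \eqref{eq:laurent}. We compute it in two ways.

\emph{Step 2: the theta side.} Choose an odd prime $\ell$, inert in the unitary case, at which $L$ is self-dual and $\widetilde\phi_\ell=1_{L_\ell^N}$. Let $\beta$ be the spherical Hecke operator of $H(\Q_\ell)$ with $\int\beta=1$ whose Satake transform is proportional to
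\[
\prod_i\bigl(X_i+X_i^{-1}-\ell^{\iota(N+1)/2}-\ell^{-\iota(N+1)/2}\bigr).
\]
This normalization is possible because the trivial representation has parameters $X_i=\ell^{\iota(N+1-2i)/2}$, where the product is non-zero.

Integrate $\omega(h)\widetilde\phi_\ell$ over the cosets of $W_1^N$ in $(W_1^\perp)^N$. As a function of $h$, the result is a spherical vector in a representation induced from the stabilizer of $W_1$. In normalized induction, $\GL(W_1)$ acts by $|\cdot|_\kk^{(N+1)/2}$. So $\beta$ kills this vector.

Thus Poisson summation along $W_1^N$ in the theta series of $\omega(\beta)\widetilde\phi$ has no zero frequency. The argument of Lemma \ref{lem:poisson} shows that this series is rapidly decreasing, and that
\[
\beta*(\theta_R\Theta_T)(ac)\ll(Ra_1)^Be^{-\gamma a_1^2/R^2}.
\]
Since $\lambda(\omega(\beta)\widetilde\phi)=\widetilde\Phi$, (S3) gives $\mathsf E(R)=\int\beta*(\theta_R\Theta_T)$. If $d=0$, this equals $\int\Theta_T$, which proves (b). Assume from now on that $d>0$.

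Insert the factor $\chi_{R^{1+\varepsilon}}$ at the cost of $o(1)$, and move $\beta$ onto it. We obtain
\begin{equation}\label{eq:thetaside}
\mathsf E(R)=\int_{[H]}\chi_R'\,\theta_R\,\Theta_T+o(1).
\end{equation}
Here $\chi_R'$ is uniformly bounded. For large $R$ it equals $1$ on $\|h\|\le\gamma R^{1+\varepsilon}$ and vanishes on $\|h\|>R^{1+2\varepsilon}$.

\emph{Step 3: the Eisenstein side.} As $R\to\infty$, the function $E(g_R,0,\widetilde\Phi)$ differs from its constant term along $Q$ by a rapidly decreasing function \cite[I.2]{MW}. The constant term is a sum $\sum_{i=0}^dE_i(g_R,s)$ over Bruhat cells \cite[II.1.7]{MW}.

The normalized exponents of $I_N(s)$ along the Borel subgroup are $s-\frac{N-1}2,\dots,s+\frac{N-1}2$. The term $E_i$ carries on $\GL_d$ the first $d-i$ of these and the negatives of the last $i$. Consequently
\[
R^{-\iota dm/2}E_i(g_R,s)=R^{\iota((d-2i)s-i(d-i))}E_i(g_1,s).
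\]
The terms with $0<i<d$ therefore contribute $O(R^{-1}\log^BR)$ to the value at $s=0$.

The term $E_0(g_1,s)$ is the genus $r$ Eisenstein series of $\widetilde\Phi(s)|_{G_r}=\Phi(s_0+s)$. By the functional equation and comparison of exponents, $E_d(g_1,s)$ is the genus $r$ Eisenstein series of $\mathcal M(s)\widetilde\Phi(s)|_{G_r}$. Regard $\mathcal M(s)$ as an operator on functions on the maximal compact subgroup. By (S2),
\[
\mathcal M(s)\widetilde\Phi(s)|_{G_r}=\Phi(s_0-s)+s\,\Psi(s_0-s)+O(s^2),\qquad\Psi=(\mathcal M'(0)\widetilde\Phi)|_{G_r}.
\]
Take constant terms at $s=0$, using (S1). This gives
\begin{equation}\label{eq:eisside}
\mathsf E(R)=\mathsf A_0(\Phi)+\iota d\,\mathsf A_{-1}(\Phi)\log R-\tfrac12\mathsf A_{-1}(\Psi)+o(1).
\end{equation}

\emph{Step 4: the section $\Psi$.} Let $f=\nu_r\wedge\eta/\mu$. We claim that $\Psi=\Phi^{\lambda_0}\otimes\lambda(\varphi_f'')$ for some Schwartz function $\varphi_f''$.

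Differentiating $\mathcal M(-s)\mathcal M(s)=1$ shows that $\mathcal M'(0)$ commutes with $\mathcal M(0)$. So $\mathcal M'(0)\widetilde\Phi$ is fixed by $\mathcal M(0)$. The vector $\mathcal M(s)\widetilde\Phi$ is a pure tensor. By the Leibniz rule, $\mathcal M'(0)\widetilde\Phi$ is a finite sum of tensors, each differing from $\widetilde\Phi$ at a single place $v$.

For $v=\infty$ the new factor lies in the $K_N'$-span of $\widetilde\Phi_\infty$, by multiplicity one. For finite $v$, a component of the new factor outside $\mathcal R(\V_v)$ would lie in a summand on which $\mathcal M(0)=-1$. Different places give different summands, so all such components vanish.

Now restrict to $G_r$. Siegel--Weil sections restrict to Siegel--Weil sections. The archimedean factors restrict to multiples of $\Phi^{\lambda_0}$, because the intertwining operator commutes with $K_r'$. This proves the claim.

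\emph{Step 5: comparison.} In the interior case, $\chi_R'\theta_R-1$ is $O(R^{-1})$ for $\|h\|<R^{1-\varepsilon}$ and $O(R^{1/10})$ everywhere. By \eqref{eq:tail} and \eqref{eq:thetaside}, $\mathsf E(R)\to\int\Theta_T$. So $\mathsf A_{-1}(\Phi)=0$ by \eqref{eq:eisside}, which proves (a).

For $f=\nu_r\wedge\eta/\mu$ we have $\Phi=\langle\eta\rangle\Phi^{\lambda_0}\otimes\lambda(\varphi_f)$. The vanishing just proved holds for every $\varphi_f$ and every $\eta$. Applying it to $\varphi_f''$ and to an $\eta$ with $\langle\eta\rangle\ne0$ gives $\mathsf A_{-1}(\Psi)=0$. Now \eqref{eq:eisside} gives (b).

In the boundary case put
\[
\psi_R=\chi_R'\theta_R-\chi_R,\qquad\psi(\Lambda)=\vartheta(\Lambda)-\zeta(1/\min\Lambda).
\]
On $Y_R$, the vectors outside $J$ have length greater than $R^{-1/2}$, so $\theta_R=\vartheta(R\Lambda_J)+O(R^{-1})$. Also $\vartheta(R\Lambda_J)=O(R^{-1})$ at the points of $Y_R$ where $\chi'_R\ne1$. Together with Step 1, this verifies the hypotheses of Lemma \ref{lem:cusp}. By \eqref{eq:log} and \eqref{eq:thetaside},
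\[
\mathsf E(R)=j_T+b_T\log R+b_T\int_\cL\psi+o(1).
\]
Comparison with \eqref{eq:eisside} proves (c), with
\[
\varphi_f'=\tfrac12(-1)^r\varphi_f''-\iota d\Bigl(\int_\cL\psi\Bigr)\varphi_f .\qedhere
\]
\end{proof}

\section{Local archimedean heights and derivatives of Eisenstein series}

\subsection{The lowering operator}
The scalar weight Eisenstein series is regular at $s_0$. For $d=0$ this is (S1). For $d>0$ we have $r\le p$. Regularity then follows from Propositions \ref{prop:nu}(b) and \ref{prop:SW}(a), since $c_q^p\ne0$.

Let $\Phi$ have component $\Phi^{\lambda_0}$ at $\sigma$, component $\Phi^l$ at the other real places, and finite part $\lambda(\varphi_f)$. In classical coordinates at $m(\alpha)$, the operator $X_r^-$ kills the holomorphic factor $e^{2\pi i\tr(T\boldsymbol\tau)}$ and acts on $C_T$ as $\partial_{E_{rr}}$; compare \cite[\S3.4]{GS}. Expanding \eqref{eq:X} at $s_0$ therefore gives
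\[
\partial_{E_{rr}}C_T=\tfrac\iota2\mathsf A_{-1}(\Phi),\qquad\partial_{E_{rr}}C_T'=\tfrac\iota2\mathsf A_0(\Phi),
\]
where the derivatives are taken in $y_\sigma$.

Combine this with Proposition \ref{prop:SW} and \eqref{eq:log}. Then replace $\alpha$ by $\alpha g$, with $g\in U_r$ of determinant one. The matrices $gE_{rr}g^*$ span all hermitian matrices. So for every $A$ we obtain, in the interior case,
\begin{equation}\label{eq:int}
\tfrac{\iota\kappa_0}2\,I_1(\alpha,A)=\langle\eta\rangle\,\partial_AC_T'(\by;\varphi_f).
\end{equation}
In the boundary case, with $\eta=\Omega^d$, we obtain
\begin{equation}\label{eq:bdry}
\tfrac\iota2\,I_{\chi_R}(\sqrt t\alpha,A)=\langle\eta\rangle\,(\partial_A\mathcal F_R)(ty)+O(t^BR^{-1/4}),
\end{equation}
where
\[
\mathcal F_R(y)=C_T'(y;\varphi_f)+\iota d\,C_T(y;\varphi_f)\log R+C_T(y;\varphi_f').
\]

\subsection{Archimedean height pairings}
For compactly supported smooth $\chi$, the definition of the current in \cite[\S\S4.3--4.4]{GS} reads
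\begin{equation}\label{eq:green}
\frac1{\vol(X,\mu)}\int_X\chi\,\g(T,\by,\varphi_f)\wedge\eta
=\operatorname*{CT}_{\rho=0}\int_1^\infty I_\chi(\sqrt t\alpha,1_r)\frac{dt}{t^{1+\rho}}-\ell_T(y)\,z(\chi).
\end{equation}
By Proposition \ref{prop:larget}, the constant term equals the convergent integral
\begin{equation}\label{eq:green2}
\int_1^\infty\bigl(I_\chi(\sqrt t\alpha,1_r)-(r-n)\,z(\chi)\bigr)\frac{dt}t .
\end{equation}
The same formula defines the pairing for the Lipschitz cutoffs of the introduction.

We will use the following elementary remark. Let $G$ be smooth, and suppose that $(\partial_AG)(t\by)=O(t^{-\gamma})$ for all $A$ and all places, locally uniformly in $\by$. Then $G(t\by)=G(\infty)+O(t^{-\gamma})$ for a constant $G(\infty)$ independent of $\by$. Indeed, $A=1_r$ gives convergence along each ray, and integrating along a path from $t\by$ to $t\by'$ compares two rays.

\begin{proof}[Proof of Theorem \ref{thm:A}]
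Let $\chi_j\to1$ be as in the introduction. Then $z(\chi_j)\to z(1)$, and $I_{\chi_j}\to I_1$ for each $t$. The integrand in \eqref{eq:green2} is $O(t^{-1/8})$ uniformly in $j$. So $\int\g\wedge\eta$ converges, and it is given by \eqref{eq:green} with $\chi=1$.

Write $z_\sigma$ for the value of $z(1)$ on $X_\sigma$, and put
\[
G(\by)=\langle\eta\rangle\,C_T'(\by;\varphi_f)-\frac{\iota\kappa_0}2\sum_\sigma z_\sigma\,\ell_{\sigma(T)}(y_\sigma).
\]
By \eqref{eq:int} and Proposition \ref{prop:larget}, the remark applies to $G$. For $T\geq0$ we have $\ell_T(t\cdot1_r)=(r-n)\log t$. Taking $\langle\eta\rangle\ne0$ therefore proves \eqref{eq:kappa}. For every $\eta$ it follows that $G(\infty)=\langle\eta\rangle\kappa(T,\varphi_f)$.

By \eqref{eq:int} with $A=1_r$, the sum over $\sigma$ of the integrals \eqref{eq:green2}, multiplied by $\iota\kappa_0/2$, equals $G(\infty)-G(\by)$. Adding the last terms of \eqref{eq:green} gives
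\[
\frac{\iota\kappa_0}2\sum_\sigma\frac1{\vol(X_\sigma,\mu)}\int_{X_\sigma}\g(T,\by,\varphi_f)\wedge\eta=G(\infty)-\langle\eta\rangle\,C'_T(\by;\varphi_f).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Put
\[
G_R=\langle\eta\rangle\mathcal F_R-\tfrac\iota2z(1)\,\ell_T .
\]
By \eqref{eq:bdry} and Proposition \ref{prop:larget},
\[
(\partial_AG_R)(ty)\ll t^{-1/8}\log^2R+t^BR^{-1/4}.
\]
Fix this exponent $B$, put $B'=4B+4$, and take $R=t^{B'}$ and $R=t^{2B'}$. Subtracting the two estimates gives $(\partial_AC_T)(ty;\varphi_f)\ll t^{-1/9}$. The remark now proves (a).

The same estimate holds with $\varphi_f'$ in place of $\varphi_f$. Taking $R=t^{B'}$ once more shows that the remark applies to $\langle\eta\rangle C_T'-\frac\iota2z(1)\ell_T$. Thus \eqref{eq:kappa} holds, and $G_R(ty)=G_R(\infty)+O(t^{-\gamma}\log R)$.

Split the integral \eqref{eq:green2} for $\chi_R$ at $t_0=R^{1/B'}$. The range $t>t_0$ contributes $O(t_0^{-1/8}\log^2R)=o(1)$. On the range $t\le t_0$ use \eqref{eq:bdry}, whose error integrates to $o(1)$, together with $z(\chi_R)=z(1)+O(R^{-1/2})$. We obtain
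\begin{align*}
\frac\iota{2\vol(X,\Omega^p)}\int_X\chi_R\,\g(T,y,\varphi_f)\wedge\Omega^d
&=G_R(t_0y)-G_R(y)-\tfrac\iota2z(1)\ell_T(y)+o(1)\\
&=G_R(\infty)-\langle\eta\rangle\mathcal F_R(y)+o(1).
\end{align*}
Since $\langle\eta\rangle=(-1)^{r-1}$, this is (b).

For (c), take $f=\nu\wedge\Omega^d/\Omega^p$, and let $\varphi_f$ be the characteristic function of a large lattice. By \eqref{eq:log} and \eqref{eq:bdry}, $b_T$ is a non-zero multiple of $\partial_{1_r}C_T$. So it suffices to show that $b_T(\sqrt t\cdot1_r)\ne0$ for some $t>0$.

The positive part of $\V_d\otimes\mathbb R$ has dimension $p-d=r-1$. By the proof of Proposition \ref{prop:nu}(c), the archimedean factor of a term of \eqref{eq:bT} is a positive multiple of
\[
t^{-\iota dr/2}\,(\cW P)(\sqrt t\,\bv^+)\,e^{-2\pi t|\bv^-|^2},\qquad\bv\in(\V_d\otimes\mathbb R)^r,\quad T(\bv)=T .
\]
Here $P$ is the sum of the squared absolute values of the maximal minors of the $(r-1)\times r$ matrix $\bv^+$. The finite factors are non-negative and not all zero.

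Suppose that $\V_d$ is positive definite or zero. Then $\bv^-=0$ and $\bv^+$ is bounded. The number $(\cW P)(0)$ is $(-1)^{r-1}$ times a Gaussian average of $P$, so it is non-zero. Hence $b_T\ne0$ for small $t$.

Suppose instead that $T\ge0$ has rank $r-1$. The Gram matrix of $\bv^+$ is at least $2T$, so $P(\bv^+)$ is bounded below by a positive constant. For large $t$, the terms with $|\bv^-|\le1$ are therefore positive, and their integral is $\gg t^{-B}$. No $\bv$ is orthogonal to an isotropic vector of $\V_d$, so the count \eqref{eq:count} for $\V_d$ bounds the other terms by $O(e^{-\gamma t})$. Hence $b_T\ne0$ for large $t$.
\end{proof}

\end{document}
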